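\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}

\title{{\bf Continuous Symmetry Breaking on Transient Transitive Graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{\textbf{Abstract}}
The classical XY and Heisenberg ferromagnets are studied on general graphs. We prove the converse of the Mermin--Wagner theorem for transitive graphs: these models are magnetized at low temperature if and only if the graph is transient. The range of temperatures does not depend on the graph, and the magnetization obeys the spin wave formula to first order. Symmetry breaking is also obtained on every graph of isoperimetric dimension larger than $2$, and on every bounded degree graph of spectral dimension larger than $2$. The proof pins all the spins and releases them one by one, always at a location where the local energy is moderate.

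\vspace{5mm}
\noindent
KEY-WORDS: Heisenberg model, XY model, transitive graph, transience, Mermin--Wagner theorem, phase transition.

\section{Introduction}

The \textit{spin $O(N)$ model} attaches a unit vector of $\R^N$ to each vertex of a graph and favours the alignment of neighbouring vectors. It is called the \textit{XY model} for $N=2$ and the \textit{Heisenberg model} for $N=3$, and it is the basic description of superfluids and isotropic magnets. The rotation symmetry is \textit{broken} when a boundary condition placed arbitrarily far away still imposes its direction on a given spin.

On $\Z^d$ the picture is classical. The symmetry is preserved for $d\le2$, by the theorem of Mermin and Wagner \cite{MW}. It is broken at low temperature for $d\ge3$, by the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}. The dividing line is therefore the one between recurrence and transience of the random walk.

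The first half of this picture extends to all recurrent graphs \cite{Cassi,MeW}, which raises the question of the converse. Pemantle and Steif \cite{PS} solved the case of trees and asked about general graphs. A converse for graphs which are transient on average was argued in the physics literature \cite{BCV}, but this hypothesis is too weak (see Section \ref{s:occurs}). Some homogeneity is needed, and the natural problem is the following: \emph{is the symmetry broken on every transient transitive graph?} For percolation and the Ising model, the corresponding problem of the existence of a phase transition was solved by Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY}; see also \cite{EST}.

The infrared bound requires reflection positivity, and the renormalization method of Balaban \cite{Bal} is built on the geometry of $\Z^d$. The recent results for Villain-type interactions \cite{Han} and for the quantum ferromagnet \cite{OAI} also concern Euclidean lattices. The closest work to ours is that of Garban and Spencer \cite{GS}. Their argument orders the XY model on graphs carrying random paths with exponential intersection tails. The XY model has since been treated in random Euclidean environments \cite{DG,DM}, and so has an anisotropic Heisenberg model on $\Z^d$ \cite{GM}. These works deal with an abelian symmetry, for which correlation inequalities allow one to discard edges. As far as we know, the problem was open for the XY model, in particular for general groups of intermediate growth. For the Heisenberg model it was open even for general groups of polynomial growth.

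Our main result (Theorem \ref{th:main}) gives symmetry breaking for both models whenever unit flows can be sent from all vertices to infinity with uniformly bounded $\ell^q$ norms, for some $q<2$. Recall that transience is the existence of a unit flow in $\ell^2$. In the proof, some spins are \textit{pinned} and the others are integrated out. The response of the system to small rotations of the pins defines an electrical network, which is the original graph when every spin is pinned. We show that releasing a pin acts on this network as a star--mesh transformation, up to the loss of a small fraction of the \textit{local energy} at that pin (the Unpinning Lemma). The difficulty is that an unbounded number of pins must be released, and that one pin may carry most of the energy.

We overcome it by averaging over the pins, in the spirit of the good locations used by Coupier and Dereudre \cite{CD} to prove percolation in the Quermass model. The local energy of an additional grain is unbounded there. However, a global additive quantity, the perimeter, limits the set of bad locations, and it is enough to act at a good one. Here the energy of a flow plays the part of the perimeter, and we only release good pins. A similar averaging of stars appears in the analysis of Gaussian elimination by Kyng and Sachdeva \cite{KS}. The Unpinning Lemma rests on the Lee--Yang property \cite{Asano,SF,Dunlop}. We turn it into inequalities by means of determinantal representations, as is done in \cite{MSS}. This is where $N\le3$ is used; the case $N\ge4$ is not treated in this paper.

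As an application, we solve the problem above for both models (Theorem \ref{th:trans}), with a universal bound on the critical temperature and the exact first order of the magnetization.

Section \ref{s:model} introduces the model and the local energy. The results are stated in Section \ref{s:results}, where Theorem \ref{th:trans} is deduced from Theorem \ref{th:main}. Section \ref{s:proof} contains the proof of Theorem \ref{th:main}.

\section{XY and Heisenberg Models}
\label{s:model}

\subsection{Notations}

Throughout, $N\in\{2,3\}$ and $n=N-1$. The unit sphere $\Sp$ of $\R^N$ carries its uniform probability measure. We write $\tau^{(k)}=\tau\cdot e_k$ for the coordinates of $\tau\in\Sp$, and $e(\theta)=\cos\theta\,e_1+\sin\theta\,e_2$.

The graph $G=(V,E)$ is infinite, connected and locally finite. For $S\subset V$, $\partial S$ is the set of vertices of $S$ having a neighbour outside $S$. A \textit{flow} is an antisymmetric function $\iota$ on oriented edges, and its divergence at $v$ is $\sum_w\iota(v,w)$. A \textit{unit flow from $x$} has divergence $1$ at $x$ and $0$ elsewhere. In $\ell^q$ norms, each edge is counted once. The resistance $R(x)$ is the infimum of $\|\iota\|_2^2$ over unit flows from $x$. It is finite exactly when $G$ is transient, and it is then attained by the \textit{current flow}. For a finite set $\Lambda\ni x$, the effective resistance $R_\Lambda(x)$ between $x$ and $V\setminus\Lambda$ increases to $R(x)$ as $\Lambda\uparrow V$.

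\subsection{The Gibbs measures}

Let $\Lambda\subset V$ be finite and $\beta>0$. The energy of $\sigma\in\Sp^\Lambda$ is
$$
H_\Lambda(\sigma)=-\sum_{\{x,y\}\in E,\ \{x,y\}\cap\Lambda\ne\emptyset}\sigma_x\cdot\sigma_y~,
\qquad\text{where }\sigma_y=e_1\text{ for }y\notin\Lambda~.
$$
We denote by $\langle\cdot\rangle_\Lambda$ the probability measure with density proportional to $e^{-\beta H_\Lambda}$, and by $m_\Lambda(x)=\langle\sigma_x^{(1)}\rangle_\Lambda$ the magnetization. Any weak limit point as $\Lambda\uparrow V$ is a Gibbs measure. If its magnetization is positive, its rotations form a continuum of distinct Gibbs measures.

\subsection{Pins and local energy}

We call \textit{ferromagnet} a finite set $W$ with a weight on $\Sp^W$ which is a finite product of factors of the two types
$$
e^{J\sigma_x\cdot\sigma_y}\quad(J\ge0)~,\qquad 1+\alpha\,\sigma_x\cdot\sigma_y\quad(0\le\alpha\le1)~.
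$$
Given a set $A\subset W$ of \textit{pins}, $Z_A$ is the function on $\Sp^A$ obtained by integrating the weight over the other spins. Put $\sigma_a=e(\theta_a)$ for $a\in A$. Then $\log Z_A$ is smooth near $\theta=0$, even, and unchanged when a constant is added to $\theta$. Hence, for $f\in\R^A$,
\begin{equation}
\label{form}
\E_A(f):=-\frac{d^2}{ds^2}\Big|_{s=0}\log Z_A\big((e(sf_a))_{a\in A}\big)=\sum_{\{a,b\}\subset A}c_A(a,b)(f_a-f_b)^2~,
\end{equation}
where $c_A(a,b)=\partial_{\theta_a}\partial_{\theta_b}\log Z_A|_{\theta=0}$ for $a\ne b$. These \textit{conductances} are nonnegative (Lemma \ref{l:one}). The \textit{stiffness} of a pin $v$ and the \textit{local energy} of $f$ at $v$ are
$$
\kappa_A(v)=\sum_{a\ne v}c_A(v,a)~,\qquad \E_{A,v}(f)=\sum_{a\ne v}c_A(v,a)(f_a-f_v)^2~.
$$

\section{Results}
\label{s:results}

\subsection{Symmetry breaking occurs}
\label{s:occurs}

\begin{theorem}
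\label{th:main}
Let $1<q<2$ and $I<\infty$. Assume that from every vertex of $G$ there is a unit flow with $\ell^q$ norm at most $I$. Then, for all $\beta>0$, all finite $\Lambda$ and all $x\in\Lambda$,
\begin{equation}
\label{main1}
m_\Lambda(x)\ge1-\frac{C_q\,I^2}{\beta}~,
\end{equation}
where $C_q$ only depends on $q$. Moreover, any unit flow $\iota\in\ell^q$ from $x$ satisfies
\begin{equation}
\label{main2}
\limsup_{\beta\to\infty}\ \sup_{\Lambda\ni x}\ \beta\,(1-m_\Lambda(x))\le\frac n2\,\|\iota\|_2^2~.
\end{equation}
\end{theorem}

The proof is given in Section \ref{s:proof}. The hypothesis follows from either of the two usual ways of saying that $G$ has dimension larger than $2$.

\begin{proposition}
\label{p:dim}
Let $d>2$. The hypothesis of Theorem \ref{th:main} holds in the following cases.
\begin{itemize}
\item[$(i)$] For some $c>0$, every finite $S\subset V$ satisfies $|\partial S|\ge c|S|^{1-1/d}$. Then $q$ and $I$ only depend on $c$ and $d$.
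\item[$(ii)$] The degrees are bounded and $\|f\|_{2d/(d-2)}\le C\|\nabla f\|_2$ for all finitely supported $f$. Then one can take the current flows.
\end{itemize}
\end{proposition}

By \cite{Var}, the inequality in $(ii)$ is equivalent to a uniform bound $O(t^{-d/2})$ on the return probabilities of the random walk.

\begin{proof}
$(i)$ For a finitely supported $f\ge0$, put $Df(v)=\max_{w\sim v}(f(v)-f(w))_+$. Then
$$
\|f\|_{d/(d-1)}\le\int_0^\infty|\{f>t\}|^{1-1/d}\,dt\le\frac1c\int_0^\infty|\partial\{f>t\}|\,dt=\frac1c\sum_vDf(v)~.
$$
Let $1<p<d$ and $k=p(d-1)/(d-p)$. We apply this bound to $f^k$ and use $D(f^k)\le kf^{k-1}Df$, H\"older's inequality and $\|Df\|_p\le\|\nabla f\|_p$. We get
\begin{equation}
\label{sob}
\|f\|_{pd/(d-p)}\le\frac kc\,\|\nabla f\|_p~,
\end{equation}
which extends to signed $f$ by considering $|f|$. Take $p=(2+d)/2$. The linear form $\nabla f\mapsto f(x)$ has norm at most $k/c$ in $\ell^p$. By the Hahn--Banach theorem, it is represented by a flow of norm at most $k/c$ in $\ell^q$, where $q=p/(p-1)<2$. Testing on indicator functions shows that this is a unit flow from $x$.

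$(ii)$ The assumption gives $R(x)\le C^2$. Let $g_\Lambda$ be the potential of the unit current from $x$ to $V\setminus\Lambda$, vanishing outside $\Lambda$. Let $g$ be its increasing limit, whose gradient is the current flow. For $s>0$, we have $\sum\nabla g_\Lambda\,\nabla(g_\Lambda\wedge s)=g_\Lambda(x)\wedge s\le s$, and all terms are nonnegative. By Fatou's lemma, the edges with both ends in $\{g\le s\}$ carry an energy at most $s$. Since $\|g\|_{2d/(d-2)}\le C^2$, there are $O(s^{-2d/(d-2)})$ other edges. Hence the $r$-th largest value of $|\nabla g|^2$ is $O(r^{-1-(d-2)/(2d)})$, uniformly in $x$. This bounds $\|\nabla g\|_q$ for $q$ close to $2$.
\end{proof}

Let us show that transience, even on average, cannot replace our hypothesis. Let $\nu$ be the $2$-adic valuation. Replace each edge $\{x,x+e_k\}$ of $\Z^3$ by a path of $1+\nu(3x_k+1)^2$ edges. These lengths have bounded averages, and the translates of the current flow of $\Z^3$ show that $R(x)$ is bounded on average over $x\in\Z^3$. Yet, for every $l$, each $x$ lies in a cube attached to the rest of the graph by only $6\cdot4^l$ paths, all longer than $l^2$. Integrating out such a path gives a constant times $1+O(e^{-c(\beta)l^2})$. So the influence of the outside on the cube tends to $0$, and there is no magnetization for any $\beta$.

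\subsection{The Mermin--Wagner bound}

The bound in the other direction is classical. We include its proof because the constant is needed.

\begin{proposition}
\label{p:MW}
On any graph, $m_\Lambda(x)^2\le(1+nR_\Lambda(x)/\beta)^{-1}$.
\end{proposition}

\begin{proof}
Let $g$ equal $1$ at $x$, vanish outside $\Lambda$ and be harmonic elsewhere. Let $X$ be the vector field which rotates each $\sigma_v$ in the plane $(e_1,e_2)$ at speed $g(v)$. Integration by parts gives $m_\Lambda(x)=\beta\langle\sigma_x^{(2)}XH_\Lambda\rangle_\Lambda$ and
$$
\beta\langle(XH_\Lambda)^2\rangle_\Lambda=\langle X^2H_\Lambda\rangle_\Lambda\le\|\nabla g\|_2^2=1/R_\Lambda(x)~.
$$
By symmetry, $\langle(\sigma^{(2)}_x)^2\rangle_\Lambda\le(1-m_\Lambda(x)^2)/n$. The Cauchy--Schwarz inequality concludes.
\end{proof}

\subsection{Phase transition on transitive graphs}

\begin{theorem}
\label{th:trans}
There is a universal constant $C$ with the following property. Let $G$ be vertex-transitive, let $x\in V$ and, for each $\beta$, let $m(\beta)$ be any limit point of $m_\Lambda(x)$ as $\Lambda\uparrow V$.
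\begin{itemize}
\item[$(i)$] If $G$ is recurrent, then $m(\beta)=0$ for all $\beta$.
\item[$(ii)$] If $G$ is transient, then $m(\beta)\ge1-C/\beta$, so that there is a continuum of Gibbs measures for every $\beta>C$. Moreover,
$$
m(\beta)=1-\frac{(N-1)R(x)}{2\beta}+o(1/\beta)\qquad\text{as }\beta\to\infty~.
$$
\end{itemize}
\end{theorem}

\begin{proof}
Statement $(i)$ follows from Proposition \ref{p:MW}. For $(ii)$ we use two known facts. First, by the finitary form of Varopoulos' theorem due to Tessera and Tointon \cite{TT}, the balls of radius $r$ of a transient transitive graph have at least $cr^3$ vertices, with $c>0$ universal. Second, in an infinite transitive graph, $|\partial S|\ge|S|/(2r)$ whenever the balls of radius $r$ have at least $2|S|$ vertices \cite{CSC,LMS}. So case $(i)$ of Proposition \ref{p:dim} holds with $d=3$ and a universal constant, and (\ref{main1}) gives the first claim.

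By (\ref{sob}) with $p=2$, case $(ii)$ of Proposition \ref{p:dim} holds too. We may thus apply (\ref{main2}) to the current flow. Proposition \ref{p:MW} provides the matching bound.
\end{proof}

\section{Proof of Theorem \ref{th:main}}
\label{s:proof}

\subsection{General scheme}

The first lemma says that the stiffness of a pin controls the whole law of the corresponding spin. It is proved in Section \ref{s:analytic}.

\begin{lemma}
\label{l:one}
In any ferromagnet, the conductances are nonnegative. Assume moreover that all the factors are exponential. Let $v\in A$, put $\sigma_v=\tau$ and $t=\tau^{(1)}\in(-1,1)$, and give the value $e_1$ to the other pins. Then $Z_A$ is a function $p(t)$, and
$$
\frac{p'(t)}{p(t)}\ge\kappa_A(v)~,\qquad
|\partial_{\theta_a}\log Z_A|\le\frac{2\,c_A(v,a)\,|\tau^{(2)}|}{1+t}\quad(a\ne v)~.
$$
\end{lemma}

Let $\gamma(K)$ be the mean of $1-t$ under the probability measure on $\Sp$ proportional to $e^{Kt}d\tau$. Laplace's method gives $K\gamma(K)\to n/2$ as $K\to\infty$, so $\gamma(K)\le C_0/K$ for all $K>0$. If a positive function $w$ satisfies $w'/w\ge K$ on $(-1,1)$, then $w(t)e^{-Kt}$ is nondecreasing, and therefore
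\begin{equation}
\label{dom}
\int(1-t)\,w(t)\,d\tau\le\gamma(K)\int w(t)\,d\tau~.
\end{equation}
So our task is to bound stiffnesses from below. The next result, proved in Section \ref{s:unpin}, describes the release of one pin. With $\delta=0$, its right-hand side would be the exact star--mesh transformation.

\begin{lemma}[The Unpinning Lemma]
\label{l:unpin}
For any $\delta\in(0,1/2]$ there exists $K(\delta)$ such that the following holds in every ferromagnet with exponential factors. If $v\in A$ and $\kappa_A(v)\ge K(\delta)$, then for all $f\in\R^{A\setminus\{v\}}$,
$$
\E_{A\setminus\{v\}}(f)\ge\min_{f_v\in\R}\big(\E_A(f)-\delta\,\E_{A,v}(f)\big)~.
$$
\end{lemma}

Let us translate it in terms of flows. For a flow $\eta$ on the network $(A,c_A)$, carried by pairs of positive conductance, define its local and total energies by
$$
Y_v=\sum_{a\ne v}\frac{\eta(v,a)^2}{c_A(v,a)}~,\qquad Y=\frac12\sum_{v\in A}Y_v~.
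$$
By duality, $\mu\in\R^A$ is the divergence of a flow of energy at most $Y$ if and only if $(\sum_a\mu_af_a)^2\le Y\,\E_A(f)$ for all $f$.

\begin{lemma}
\label{l:flow}
Under the assumptions of Lemma \ref{l:unpin}, let $\eta$ have divergence $0$ at $v$. Then there is a flow on $(A\setminus\{v\},c_{A\setminus\{v\}})$ with the same divergence and with energy at most $Y+2\delta Y_v$.
\end{lemma}

\begin{proof}
The form $\E_A-\delta\E_{A,v}$ corresponds to multiplying the conductances at $v$ by $1-\delta$. In this network, $\eta$ has energy at most $Y+2\delta Y_v$. So its divergence $\mu$ satisfies
$$
\Big(\sum_a\mu_af_a\Big)^2\le(Y+2\delta Y_v)\big(\E_A(f)-\delta\E_{A,v}(f)\big)~.
$$
The left-hand side does not depend on $f_v$. We minimize over $f_v$, then apply Lemma \ref{l:unpin} and duality.
\end{proof}

Now fix $\Lambda$. Let $W$ consist of $\Lambda$ and its neighbours, with one factor $e^{\beta\sigma_x\cdot\sigma_y}$ for each edge meeting $\Lambda$. In the rest of this subsection, all sets of pins contain $W\setminus\Lambda$. The next lemma is where good locations are used.

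\begin{lemma}
\label{l:good}
Let $\delta\in(0,1/2]$, let $A$ be a set of pins and $x\in A\cap\Lambda$. Assume that $\kappa_{A'}(v)\ge K(\delta)$ for all $A'\supsetneq A$ and all $v\in A'\setminus A$. Let $\iota$ be a unit flow from $x$ in $G$, and let $\iota_1\ge\dots\ge\iota_M$ be its absolute values on the edges meeting $\Lambda$. Then
\begin{equation}
\label{key}
\frac1{\kappa_A(x)}\le\frac1\beta\sum_{r=1}^M(11r)^{8\delta}\,\iota_r^2~.
\end{equation}
\end{lemma}

\begin{proof}
Let $\varepsilon_1,\dots,\varepsilon_M$ be the corresponding edges. Let $\mathcal F_r$ be the ferromagnet in which $\varepsilon_1,\dots,\varepsilon_r$ are deleted, and $T_r$ the set of their ends which are not in $A$. Thus $|T_r|\le2r$. For $r=M,M-1,\dots,0$, we build a set $B\subset W\setminus A$ of additional pins, and a flow $\eta$ on the network of $\mathcal F_r$ with pins $A\cup B$, such that:
\begin{itemize}
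\item[(C1)] $T_r\subset B$ and $|B|\le4r$;
\item[(C2)] the sum of $\eta$ and of the restriction of $\iota$ to $\varepsilon_1,\dots,\varepsilon_r$ has divergence $1$ at $x$ and $0$ on $B$.
\end{itemize}
We start with $B=T_M=W\setminus A$ and $\eta=0$. The passage from $r$ to $r-1$ has two parts.

\emph{Restoring an edge.} Both ends of $\varepsilon_r$ are pinned. Restoring this edge therefore adds $\beta$ to their conductance and leaves the other conductances unchanged. We add to $\eta$ the value of $\iota$ on $\varepsilon_r$. Since $(a+b)^2/(c+\beta)\le a^2/c+b^2/\beta$, the energy $Y$ increases by at most $\iota_r^2/\beta$.

\emph{Releasing good pins.} Suppose that $k=|B|>4(r-1)$. Call $v\in B$ \textit{good} if $Y_v\le4Y/k$. The local energies add up to $2Y$, so fewer than $k/2$ pins of $B$ are not good. Also $|T_{r-1}|<k/2$. Hence there is a good pin $v\in B\setminus T_{r-1}$.

No deleted edge touches $v$, so $\eta$ has divergence $0$ at $v$ by (C2). All deleted edges have both ends pinned, so the stiffness of $v$ in $\mathcal F_{r-1}$ equals its stiffness $\kappa_{A\cup B}(v)\ge K(\delta)$ in the full model. By Lemma \ref{l:flow}, we can remove $v$ from $B$ and keep (C2), while multiplying the energy by at most $1+8\delta/k$. We repeat this until $|B|\le4(r-1)$.

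In the whole construction, each value of $k$ is used at most once. The term $\iota_r^2/\beta$ is added when $|B|\le4r$, so it is afterwards multiplied by at most
$$
\prod_{k=1}^{4r}\Big(1+\frac{8\delta}k\Big)\le e^{8\delta(1+\log4r)}\le(11r)^{8\delta}~.
$$
At the end, $B$ is empty and $\eta$ is a flow on $(A,c_A)$ with divergence $1$ at $x$. Its energy $Y$ is at most the right-hand side of (\ref{key}). The Cauchy--Schwarz inequality gives $1\le Y\kappa_A(x)$.
\end{proof}

Theorem \ref{th:main} now follows. Take $\delta=(2/q-1)/16$, so that
$$
L_q=\sum_{r\ge1}(11r)^{8\delta}r^{-2/q}<\infty~,
$$
and assume $\beta\ge K(\delta)L_qI^2$. We claim that
\begin{equation}
\label{stiff}
\kappa_A(x)\ge\frac{\beta}{L_qI^2}\quad\text{for every set of pins $A$ and every }x\in A\cap\Lambda~.
\end{equation}
We argue by downward induction on $|A|$. The assumption of Lemma \ref{l:good} is empty for $A=W$. For other sets, it follows from (\ref{stiff}) for strictly larger sets. A flow with $\|\iota\|_q\le I$ satisfies $\iota_r\le Ir^{-1/q}$, so (\ref{key}) gives (\ref{stiff}).

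For $A=(W\setminus\Lambda)\cup\{x\}$, the function $p$ of Lemma \ref{l:one} is proportional to the density of $\sigma_x$ under $\langle\cdot\rangle_\Lambda$. By (\ref{dom}),
\begin{equation}
\label{mag}
1-m_\Lambda(x)\le\gamma(\kappa_A(x))\le C_0L_qI^2/\beta~.
\end{equation}
This proves (\ref{main1}) with $C_q=L_q\max(C_0,2K(\delta))$, the bound being trivial for smaller $\beta$.

Finally, fix any smaller $\delta>0$. By (\ref{stiff}), Lemma \ref{l:good} applies with this $\delta$ once $\beta$ is large, uniformly in $\Lambda$. Since $K\gamma(K)\to n/2$, (\ref{key}) and the first inequality of (\ref{mag}) bound the left-hand side of (\ref{main2}) by $\frac n2\sum_r(11r)^{8\delta}\iota_r^2$, where $(\iota_r)$ is now the decreasing rearrangement of $|\iota|$ on all of $E$. Letting $\delta\to0$ gives (\ref{main2}) by dominated convergence.

\subsection{Proof of the Unpinning Lemma}
\label{s:unpin}

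\subsubsection{Outline}

The pin is released gradually. For an integer $j\ge0$, set
$$
Z^j(\sigma)=\int(1+\sigma_v\cdot\tau)^j\,Z_A\big(\tau,(\sigma_a)_{a\ne v}\big)\,d\tau~.
$$
This is the function $Z_A$ of a ferromagnet with one more vertex. Denote by $\E^j$ its form (\ref{form}), and by $c^j_a$, $\kappa^j$ and $\E^j_v$ its conductances, stiffness and local energy at $v$. For the original model we write $c_a=c_A(v,a)$ and $\kappa=\kappa_A(v)$, and we assume $\kappa\ge1$.

We have $\E^0=\E_{A\setminus\{v\}}$. Up to a constant, $Z^j$ is the convolution of $Z_A$ with a rotation invariant approximate identity, so $\E^j\to\E_A$ as $j\to\infty$. We first bound $c_a^j$, then compare $\E^{j-1}$ with $\E^j$. The comparison involves the Laplacian $\Delta$ of the sphere and the following estimate, proved in Section \ref{s:analytic}.

\begin{lemma}
\label{l:four}
In any ferromagnet, let $v\in A$ and $f\in\R^A$ with $f_v=0$. For $\tau$ near $e_1$, put
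$$
\varphi(\tau)=\frac{d^2}{ds^2}\Big|_{s=0}\log Z_A\big(\tau,(e(sf_a))_{a\ne v}\big)~.
$$
Then $|\Delta\varphi(e_1)|\le12\,\E_{A,v}(f)$.
\end{lemma}

\subsubsection{The conductances of the softened pin}

Let $p$ be as in Lemma \ref{l:one} and $w(t)=(1+t)^{j-1}p(t)$, for $j\ge1$. The first derivatives of $Z^j$ vanish at $\theta=0$. Differentiating under the integral, then using Lemma \ref{l:one} and $(\tau^{(2)})^2\le1-t^2$, we get
$$
c^j_a=\frac{j\int\tau^{(2)}\,(\partial_{\theta_a}\log Z_A)\,w(t)\,d\tau}{\int(1+t)\,w(t)\,d\tau}
\le2j\,c_a\,\frac{\int(1-t)\,w(t)\,d\tau}{\int(1+t)\,w(t)\,d\tau}~.
$$
Moreover $w'/w\ge\kappa+(j-1)/2\ge(\kappa+j)/2$. In particular $\int t\,w\,d\tau\ge0$, and (\ref{dom}) yields
\begin{equation}
\label{soft}
c^j_a\le\frac{4C_0\,j}{j+\kappa}\,c_a~.
\end{equation}

\subsubsection{From $j$ to $j-1$}

On functions of $t=\sigma_v\cdot\tau$, the Laplacian in $\sigma_v$ acts as $(1-t^2)\partial_t^2-nt\,\partial_t$. Hence
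$$
\big(\Delta+j(j+n-1)\big)(1+t)^j=j(2j+n-2)(1+t)^{j-1}~.
$$
With all derivatives taken in $\sigma_v$, it follows that
\begin{equation}
\label{rec}
D:=j(2j+n-2)\frac{Z^{j-1}}{Z^j}=j(j+n-1)+\Delta\log Z^j+|\nabla\log Z^j|^2~.
\end{equation}
Since $Z^j\le2Z^{j-1}$, we have $D\ge j(2j+n-2)/2\ge j^2/2$. When all the pins equal $e_1$, the right-hand side of (\ref{rec}) is $j(j+n-1)-n\kappa^j$ by symmetry. So we also get $\kappa^j\le j/2$.

Let $f\in\R^A$ and $b=\sum_ac^j_a(f_a-f_v)$. Subtracting a constant, assume for a moment that $f_v=0$, and evaluate (\ref{rec}) at $\sigma_a=e(sf_a)$. Then $D$ is even in $s$, and $\nabla\log Z^j=sb\,e_2+O(s^2)$. Lemma \ref{l:four}, applied to $Z^j$, gives
\begin{equation}
\label{step}
\E^j(f)-\E^{j-1}(f)=\frac{D''(0)}{D(0)}\le\frac{24\,\E^j_v(f)+4b^2}{j^2}~.
\end{equation}
The two outer terms are unchanged when a constant is added to $f$, so the inequality holds for any $f_v$.

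Now fix $f$ outside $v$. Let $\bar\E^j$, $S^j$, $\bar\E$ and $S$ be the minima over $f_v$ of $\E^j$, $\E^j_v$, $\E_A$ and $\E_{A,v}$ respectively. For any value of $f_v$, the number $X=\E^j_v(f)-S^j\ge0$ satisfies
$$
\E^j(f)=\bar\E^j+X~,\qquad b^2=\kappa^jX\le jX/2~.
$$

\textbf{Case 1:} $j\ge6$. Then $24/j^2+2/j\le1$, and (\ref{step}) gives $\E^{j-1}(f)\ge\bar\E^j-24S^j/j^2$ for every $f_v$. By (\ref{soft}),
$$
\bar\E^{j-1}\ge\bar\E^j-\frac{96\,C_0\,S}{j(j+\kappa)}~.
$$

\textbf{Case 2:} $1\le j\le5$. Here we keep the value of $f_v$ for which $\E_{A,v}(f)=S$. By (\ref{step}) and (\ref{soft}),
$$
\E^{j-1}(f)\ge\E^j(f)-\frac{34}{j^2}\,\E^j_v(f)\ge\E^j(f)-\frac{136\,C_0\,S}{j(j+\kappa)}~.
$$

We add these inequalities, using $\E^5(f)\ge\bar\E^5$ and $\bar\E^j\to\bar\E$. We obtain
$$
\E_{A\setminus\{v\}}(f)\ge\bar\E-136\,C_0\,S\sum_{j\ge1}\frac1{j(j+\kappa)}~.
$$
The series tends to $0$ as $\kappa\to\infty$. Since $\bar\E-\delta S=\min_{f_v}(\E_A(f)-\delta\E_{A,v}(f))$, the Unpinning Lemma is proved.

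\subsection{Proofs of the analytic lemmas}
\label{s:analytic}

The factor $e^{J\sigma_x\cdot\sigma_y}$ is the limit, with all its derivatives, of $(1+J\sigma_x\cdot\sigma_y/k)^k$. It is therefore enough to prove the inequalities of Lemmas \ref{l:one} and \ref{l:four} when all the factors have the form $1+\alpha\,\sigma_x\cdot\sigma_y$. We assume this from now on. Let $d_x$ be the number of factors involving $x$.

For $N=3$, we parametrize the complex sphere by
\begin{equation}
\label{param}
\sigma(\zeta,\zeta')=\frac{\big(\zeta\zeta'+1,\ -\ii(\zeta\zeta'-1),\ \zeta-\zeta'\big)}{\zeta+\zeta'}~.
\end{equation}
For $N=2$, we use the single variable $\zeta=\zeta'$. In both cases, $\zeta=\zeta'=e^{\ii\theta}$ corresponds to $e(\theta)$.

A polynomial has the \textit{half-plane property} if it does not vanish when all its variables have positive real parts. The following operations preserve this property, unless they produce the zero polynomial \cite{COSW}:
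\begin{itemize}
\item differentiation in a direction with nonnegative coordinates;
\item setting a variable equal to $0$;
\item polarization in a variable $\zeta$ of degree at most $d$, which replaces $\zeta^k$ by $\binom dk^{-1}$ times the $k$-th elementary symmetric function of $d$ new variables (the Grace--Walsh--Szeg\H{o} theorem).
\end{itemize}
The next statement is a form of the Lee--Yang theorems of \cite{Asano,SF,Dunlop}. We prove it in our coordinates.

\begin{lemma}
\label{l:LY}
The function $P=Z_A\prod_{a\in A}(\zeta_a+\zeta'_a)^{d_a}$ is a real homogeneous polynomial with the half-plane property.
\end{lemma}

\begin{proof}
For $A=W$, $P$ is a product of quadratic forms
$$
Q=2\alpha(\zeta_x\zeta_x'+\zeta_y\zeta_y')+(1+\alpha)(\zeta_x\zeta_y+\zeta_x'\zeta_y')+(1-\alpha)(\zeta_x\zeta_y'+\zeta_x'\zeta_y)~.
$$
The Hessian of $Q$ has eigenvalues $2+2\alpha$, $2\alpha-2$, $0$ and $-4\alpha$, of which only one is positive. Suppose that $Q(u+\ii u')=0$, where $u$ has positive coordinates and $u'$ is real. Then $u$ and $u'$ are $Q$-orthogonal and $Q(u')=Q(u)>0$, which is impossible.

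It remains to integrate out one spin, with variables $\zeta,\zeta'$ and exponent $d$. The result is not the zero polynomial, since $Z_A>0$ when all the pins equal $e_1$. For $N=2$, the integration extracts the coefficient of $\zeta^d$, up to a constant. This amounts to differentiating $d$ times and setting $\zeta=0$.

For $N=3$, the polynomial has degree at most $d$ in each of $\zeta$ and $\zeta'$. On the real sphere, $\zeta/(\zeta+\zeta')=(1+\sigma^{(3)})/2$ is uniform on $[0,1]$. Given $\sigma^{(3)}$, the argument of $\zeta+\zeta'=2/(\sigma^{(1)}-\ii\sigma^{(2)})$ is uniform. So, for $0\le k,l\le d$, the mean of $\zeta^k\zeta'^{\,l}/(\zeta+\zeta')^d$ is $k!\,l!/(d+1)!$ if $k+l=d$, and $0$ otherwise. Up to the factor $d+1$, the same linear form is obtained by polarizing in $\zeta$ and in $\zeta'$, applying $\prod_{m=1}^d(\partial_{\zeta_m}+\partial_{\zeta'_m})$ and setting the new variables to $0$.

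In both cases, the coefficients remain real and the polynomial remains homogeneous.
\end{proof}

Let $\one$ be the vector with all coordinates equal to $1$. By Lemma \ref{l:LY}, $P$ is hyperbolic with respect to $\one$: for real $u$, the polynomial $z\mapsto P(u+z\one)$ has only real roots. We use the theorem of Helton and Vinnikov \cite{HV}, in the form given in \cite{LPR}: \emph{a real homogeneous polynomial in three variables $(z,y,s)$, hyperbolic with respect to $(1,0,0)$ and equal to $1$ there, can be written $\det(z\,\mathrm{Id}+yU+sF)$ with real symmetric matrices $U$ and $F$.} Thus, for any real vectors $u$ and $u'$,
\begin{equation}
\label{det}
P(\one+yu+su')=P(\one)\det(\mathrm{Id}+yU+sF)~,
\end{equation}
and we may take $U$ diagonal, with entries $\lambda_k$. Recall that $P$ has no zero with positive coordinates. Hence $\lambda_k\in[0,1]$ if the coordinates of $u$ are in $[0,1]$, and $F$ is positive semidefinite if those of $u'$ are nonnegative. We denote by $u_a$ the vector equal to $1$ on the variables of the pin $a$ and to $0$ elsewhere.

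\begin{proof}[Proof of Lemma \ref{l:one}]
Take $\tau=e(\theta)$ and $t=\cos\theta$. We use (\ref{det}) with $u=u_v$, $u'=u_a$ and $y=e^{\ii\theta}-1$. Put
$$
h_k(t)=|1+y\lambda_k|^2=1-2\lambda_k(1-\lambda_k)(1-t)\ \ge\ \frac{1+t}2~.
$$
Taking moduli at $s=0$ gives $p(t)=p(1)\prod_kh_k(t)^{1/2}$. So $\log p$ is concave, and $p'(t)/p(t)\ge p'(1)/p(1)=\kappa_A(v)$. Next, with $s=e^{\ii\theta_a}-1$, we find at $\theta_a=0$
$$
\partial_{\theta_a}\log Z_A=\mathrm{Re}\sum_k\frac{\ii F_{kk}}{1+y\lambda_k}=\rho(t)\sin\theta~,
\qquad\rho(t)=\sum_k\frac{F_{kk}\lambda_k}{h_k(t)}~.
$$
Hence $c_A(v,a)=\rho(1)\ge0$ and $0\le\rho(t)\le2c_A(v,a)/(1+t)$. For a general $\tau$, invariance under the isometries fixing $e_1$ shows that the gradient of $\log Z_A$ in $\sigma_a$ is $\rho(t)(\tau-te_1)$. Its second coordinate is $\partial_{\theta_a}\log Z_A$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:four}]
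We use $\tau^{(2)}$ and $\tau^{(3)}$ as coordinates near $e_1$, the second one being absent if $N=2$. The function $\varphi$ is analytic, and even in each coordinate by reflection symmetry. So $e_1$ is a critical point, $\varphi_{23}=0$ and $\Delta\varphi=\varphi_{22}+\varphi_{33}$ there.

Put $u'=\sum_af_au_a$ and $u''=\sum_af_a^2u_a$. Let $u$ be a vector with coordinates in $[0,1]$, supported on the variables of $v$. Let $\psi(y)$ be the value of $\varphi$ at the complex spin given by the variables of $v$ in $\one+yu$. The variables of a pin $a\ne v$ equal $e^{\ii sf_a}=1+\ii sf_a-s^2f_a^2/2+O(s^3)$, and $\log Z_A-\log P$ is affine in $s$. Therefore $\psi=g_1-g_2$, where
$$
g_1(y)=-\partial_{u'}^2\log P(\one+yu)~,\qquad g_2(y)=\partial_{u''}\log P(\one+yu)~.
$$
Applying (\ref{det}) to the pairs $(u,u')$ and $(u,u'')$, we get
$$
g_1(y)=\sum_{k,l}\frac{F_{kl}^2}{(1+y\lambda_k)(1+y\lambda_l)}~,\qquad
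g_2(y)=\sum_k\frac{\tilde F_{kk}}{1+y\tilde\lambda_k}~,
$$
with $\lambda_k,\tilde\lambda_k\in[0,1]$ and $\tilde F_{kk}\ge0$. Term by term, both functions satisfy $0\le g''(0)\le-3g'(0)$. Moreover $g_1'(0)=g_2'(0)$, because $e_1$ is a critical point of $\varphi$. Hence
\begin{equation}
\label{psi}
|\psi''(0)|\le-3g_2'(0)=-3\sum_{a\ne v}f_a^2\,\partial_u\partial_{u_a}\log Z_A(\one)~.
\end{equation}

By (\ref{param}), the direction $u_a$ moves $\sigma_a$ with velocity $-\ii e_2$. For $u=u_v$, inequality (\ref{psi}) thus reads
$$
|\varphi_{22}|\le3\,\E_{A,v}(f)~.
$$
This settles the case $N=2$. For $N=3$, let $u$ increase $\zeta_v$ only. Then $\sigma_v$ moves with velocity $(-\ii e_2+e_3)/2$. The component along $e_3$ does not contribute to the right-hand side of (\ref{psi}), by reflection symmetry. We obtain
$$
\tfrac14|\varphi_{33}-\varphi_{22}|\le\tfrac32\,\E_{A,v}(f)~.
$$
So $|\varphi_{33}|\le9\,\E_{A,v}(f)$, and the lemma follows.
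\end{proof}

\end{document}
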